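\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathfrak A}
\newcommand{\T}{\mathcal T}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CAR}{CAR}

\begin{document}
\title{Screening in the Kondo Model and Thermodynamics of Stacked Impurities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a spin $\frac12$ impurity with a sufficiently weak antiferromagnetic coupling to a metal is screened at zero temperature. The result holds for the s-d Hamiltonian itself, in particular on the lattice $\ZZ^d$, and for any number of channels. The equilibrium states tend to a single, rotation invariant ground state when temperature and magnetic field are removed in any order, and the Curie constant vanishes. The proof confines the interaction to a slab on a light ray. There impurities can be stacked without affecting each other's free energy. The thermodynamic stability of the stack bounds the degeneracy of the ground state by an entropy at a temperature where perturbation theory converges.
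\end{abstract}
\tableofcontents

\section{Introduction}
A small amount of iron in a noble metal produces a minimum of the resistance at low temperature. Kondo \cite{kondo} explained this by an antiferromagnetic exchange $J>0$ between the spin of the impurity and the conduction electrons. His s-d Hamiltonian has since been applied to heavy fermion compounds and quantum dots, and it is a standard example of an interaction which becomes strong at low energy. An account of the subject is given in \cite{hewson}.

The basic prediction is that the impurity loses its magnetic moment. A free spin is completely polarized at zero temperature by an arbitrarily small field, and its susceptibility obeys Curie's law. For $J>0$, however small, both properties are expected to disappear below a temperature of order $\exp(-1/\rho_0J)$, where $\rho_0$ is the density of states at the Fermi level. For $J<0$ the moment is expected to survive.

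The evidence is strong. It comes from Anderson's scaling argument \cite{anderson}, Wilson's numerical renormalization group \cite{wilson} and the analysis of the strong coupling fixed points by Nozi\`eres and Blandin \cite{nb}. Andrei and Wiegmann \cite{andrei,wiegmann} solved a version with linear dispersion and a special cutoff by the Bethe ansatz.

Much less has been proved. Mattis \cite{mattis} determined the total spin of the ground state of a finite system. This does not decide the question, because his argument is insensitive to $\rho_0$, whereas a weakly coupled moment is expected to remain free if $\rho_0=0$ \cite{wf}. Spohn \cite{spohn} analyzed the ground states of the spin-boson model, which is related to an anisotropic Kondo model by bosonization. Benfatto, Gallavotti and Jauslin \cite{bgj,gj} exhibited the effect in hierarchical models, whose renormalization group is an explicit map in finitely many variables. We know of no proof of screening for the s-d Hamiltonian in infinite volume. The obstacle is that the effective coupling leaves the domain of the known convergent expansions.

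A way around this obstacle was suggested by Affleck and Ludwig \cite{al}. They conjectured that the entropy of an impurity decreases under renormalization. A system whose entropy has dropped below $\log2$ should then be unable to return to a free spin. For pointlike defects in a conformal field theory this ``$g$-theorem'' was derived, at the level of theoretical physics, by Friedan and Konechny \cite{fk} and by Casini, Salazar Landea and Torroba \cite{cst}. To turn the suggestion into a proof one needs monotonicity for a true conduction band. One also needs a lower bound on the entropy in the presence of a moment. The latter is not automatic: the impurity entropy is a difference of two entropies, and for general boundaries it can be negative.

Our tool has an analogue in relativistic quantum field theory. Fredenhagen and Lindner \cite{fl} replaced the Cauchy surface of the Hamiltonian formalism by a slab of finite thickness in time. The interaction then enters through a cocycle with a generator localized in the slab. A change of the slab changes this cocycle only by a coboundary, and therefore leaves the equilibrium state unchanged. Together with Araki's expansion and the decay of correlations, this gave them the thermodynamic limit.

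Near the Fermi level, the electrons which see an impurity form a chiral field, for which translations in space and in time coincide. A region of space is then itself a slab in the above sense. A similar coboundary argument shows that an impurity can be moved away from its neighbours without changing the partition function, so the free energies of adjacent impurities add exactly. The free mobility of chiral defects and the decoupling of chiral impurities are known in the physics literature \cite{bg,las}. We use them to realize the free energy of one impurity as the free energy per site of an extended system. The extended system has positive specific heat and positive entropy, and two distinct ground states of the impurity would allow it to store one bit per site. This gives both of the missing inequalities.

It then suffices to compute the entropy at the temperature $J^8$, where the perturbation series converges. The result is smaller than $\log2$, and screening follows (Theorem \ref{thm:main}).

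\section{Impurity dynamics}\label{sec:model}
An impurity at one site sees the metal only through the local density of states. This is a finite positive measure $\nu$ on the energy axis, with the Fermi level at $0$. We assume throughout:
\begin{quote}
$\nu$ has compact support, and near $0$ it has a smooth density $\rho$ with $\rho_0:=\rho(0)>0$.
\end{quote}
For nearest neighbour hopping on $\ZZ^d$, $\nu$ is the spectral measure of the one-particle Hamiltonian in the vector $\delta_0$. The assumption holds if the Fermi energy lies inside the band and is not one of the finitely many critical values of the dispersion relation. Electrons orthogonal to the cyclic subspace of $\delta_0$ stay free and are omitted.

For $k\ge1$ channels the one-particle space is $\mathfrak h=L^2(\nu)\otimes\CC^2\otimes\CC^k$, and the Hamiltonian is multiplication by the energy $\e$. The algebra of observables $\A$ is the even part of $M_2(\CC)\otimes\CAR(\mathfrak h)$. The free dynamics is $\alpha_t(a^*(f))=a^*(e^{it\e}f)$ and acts trivially on $M_2(\CC)$. With $\psi_{\mu i}=a(1\otimes e_\mu\otimes e_i)$ the Kondo interaction is
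\begin{equation}
V=J\sum_{a=1}^3\sum_{i=1}^k\sum_{\mu,\mu'=1}^2S^a\,\psi^*_{\mu i}T^a_{\mu\mu'}\psi_{\mu'i}\ .
\end{equation}
Both the impurity spin $S^a$ and the matrix $T^a$ are one half of the $a$-th Pauli matrix.

Let $\langle\,\cdot\,\rangle_\beta$ be the product of the unnormalized trace of the impurity and the quasi-free KMS state of the electrons. We write $A(\tau)$ for $\alpha_{-i\tau}(A)$ inside analytically continued correlation functions, and $\T$ for ordering in $\tau$. The time ordered two-point function of the electrons is given by the $\beta$-antiperiodic extension of
\begin{equation}\label{eq:G}
G(\tau)=e^{-\tau\e}(1+e^{-\beta\e})^{-1},\qquad0<\tau<\beta\ .
\end{equation}

A self-adjoint $W\in\A$ generates a cocycle by $\dot U_W(t)=iU_W(t)\alpha_t(W)$, $U_W(0)=1$. The perturbed dynamics is $\alpha^W_t=\mathrm{Ad}\,U_W(t)\circ\alpha_t$. We denote its generator by $i[H_W,\cdot\,]$; the domain does not depend on $W$. The impurity partition function and the perturbed KMS state are
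\begin{equation}\label{eq:z}
z(\beta,W)=\langle U_W(i\beta)\rangle_\beta=\big\langle\T e^{-\int_0^\beta W(\tau)d\tau}\big\rangle_\beta\ ,\qquad
\omega^W_\beta(A)=\frac{\langle A\,U_W(i\beta)\rangle_\beta}{z(\beta,W)}\ .
\end{equation}
On a lattice, $z$ is the infinite volume limit of the ratio of the partition functions with and without the impurity. We use the following facts from the theory of bounded perturbations of KMS states \cite{araki}, \cite[Section 5.4.1]{br}, \cite[Section 5]{djp}.
\begin{itemize}
\item[(A1)] In a KMS state, a time ordered correlation function with times in $[0,\beta]$ is bounded by the product of the norms of its entries. The correlation functions of $\omega_\beta^W$ are obtained by inserting $e^{-\int W}$ under $\T$ and dividing by $z$.
\item[(A2)] Perturbations may be performed in successive steps. One has $|\log z(\beta,W)-\log z(\beta,W')|\le\beta\|W-W'\|$ and $\partial_h\log z(\beta,W-hB)=\beta\,\omega_\beta^{W-hB}(B)$.
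\item[(A3)] Let $(\pi,\Omega)$ be the GNS representation of $\omega^W_\beta$, with Liouvillean $\mathcal L$. Then $e^{-\beta(\mathcal L+\pi(W'))}$ is the relative modular operator of the perturbed vector with respect to $\Omega$. Hence
\[\|e^{-\beta(\mathcal L+\pi(W'))/2}\pi(A)\Omega\|^2\le\|A\|^2\,z(\beta,W+W')/z(\beta,W)\ .\]
\end{itemize}
Let $A$ be in the domain of the generator, with $q=\omega^W_\beta(A^*A)>0$. By (A3) and Jensen's inequality,
\begin{equation}\label{eq:jensen}
\log\frac{z(\beta,W+W')}{z(\beta,W)}\ge\log\frac q{\|A\|^2}-\frac\beta q\,\omega_\beta^W\big(A^*[H_W,A]+A^*W'A\big)\ .
\end{equation}

A magnetic moment shows up as a sensitivity of the cold system to small perturbations. We admit all of them.
\begin{definition}
A zero temperature state of $V$ is a weak-$*$ limit on $\A$ of a sequence $\omega_{\beta_n}^{V+W_n}$ with $\beta_n\to\infty$, $W_n=W_n^*\in\A$ and $\|W_n\|\to0$.
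\end{definition}
For $J=0$ there are zero temperature states with the impurity spin pointing in any direction. Our aim is to show that for small $J>0$ there is only one.

\section{Slab description of the interaction}\label{sec:slab}
In this section the electrons are chiral. Their one-particle space is $L^2(\RR,dx)\otimes\CC^{2k}$, with Hamiltonian $p=-i\partial_x$, so that $\alpha_t$ shifts supports by $-t$. We also allow a larger impurity algebra $\mathfrak B=M_2(\CC)\otimes\CAR(\mathfrak m)$, where $\dim\mathfrak m<\infty$. The free dynamics is trivial on $\mathfrak B$, and $\langle\,\cdot\,\rangle_\beta$ contains the unnormalized trace of this matrix algebra.

\begin{definition}
A slab interaction of width $L$ is an even self-adjoint polynomial in elements of $\mathfrak B$ and in operators $a(f)$, $a^*(f)$ with $f$ supported in $[0,L]$. The stack of slab interactions $W_1,\dots,W_m$ is $\sum_j\hat W_j$. Here $\hat W_j$ is the translate of $W_j$ to $[(j-1)L,jL]$, built with its own copy of $\mathfrak B$.
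\end{definition}

At low temperature the electrons in neighbouring slabs are strongly correlated. Nevertheless the following holds. The first half of the proof parallels the argument of \cite[Propositions 2 and 4]{fl}.

\begin{proposition}\label{prop:factor}
For every stack and every $\beta>0$,
\[z\Big(\beta,\sum_j\hat W_j\Big)=\prod_jz(\beta,W_j)\ .\]
\end{proposition}
\begin{proof}
Put $W=\hat W_1$, $W'=\sum_{j>1}\hat W_j$ and $X=U_W(t)$ with $t>0$. The unitary $X$ is even, and it belongs to the algebra generated by the first impurity and the fields in $[-t,L]$. It therefore commutes with $W'$. The cocycle relation gives
\[U_W(s)\alpha_s(X)=U_W(s+t)=X\alpha_t(U_W(s))\ .\]
So $X$ is in the domain of the generator, and $WX+[H_0,X]=X\alpha_t(W)$. Consequently the cocycle $s\mapsto X^*U_{W+W'}(s)\alpha_s(X)$ has the generator
\[X^*(W+W')X+X^*[H_0,X]=\alpha_t(W)+W'\ .\]
We take its expectation value and continue to $s=i\beta$. By the KMS condition the last factor $\alpha_s(X)$ can be moved to the front, where it cancels $X^*$. Hence
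\[z(\beta,W+W')=z(\beta,\alpha_t(W)+W')\qquad\text{for all }t>0\ .\]

Now expand the right hand side by \eqref{eq:z} and Wick's theorem. A contraction between $\alpha_t(W)$ and $W'$ is a matrix element of $e^{\pm itp}G(\tau)$ between fixed vectors. It tends to zero as $t\to\infty$ by the Riemann-Lebesgue lemma. The terms without such contractions sum to $z(\beta,W)z(\beta,W')$, each factor being formed with its own impurities. By (A1) the limit may be taken term by term. Induction on $m$ completes the proof.
\end{proof}

\section{Ground states of the impurity dynamics: General discussion}
We now draw the thermodynamic consequences of Proposition \ref{prop:factor}. In section \ref{sec:finite} the stack is placed on a ring, where its partition function is a trace. In section \ref{sec:band} the resulting inequalities are transferred to a conduction band. In section \ref{sec:deg} they yield a criterion for the uniqueness of the zero temperature state.

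\subsection{The case of finite width}\label{sec:finite}
Regard $[0,mL]$ as part of a ring of length $\Lambda=mL+R$ with antiperiodic boundary conditions. Let $H_\Lambda$ be the second quantization of $p$ on the ring, in the Fock space over the filled Fermi sea and with ground state energy $0$. Its partition function is
\[Z_0=\prod_{n\ge0}\big(1+e^{-2\pi\beta(n+1/2)/\Lambda}\big)^{4k}\ .\]
Comparison of the sum with an integral gives
\begin{equation}\label{eq:Z0}
\Big|\log Z_0-\frac{k\pi\Lambda}{6\beta}\Big|\le4k\log2\ .
\end{equation}
We attribute to each slab its share of this quantity and define
\[\Phi(\beta,W)=\log z(\beta,W)+\frac{k\pi L}{6\beta}\ .\]

\begin{theorem}\label{thm:ring}
Let $I\subset(0,\infty)$ be compact. There are $R$ and $C_I$ such that for all $\beta\in I$, all $m$ and all slab interactions $W_1,\dots,W_m$ of width $L$, the Hamiltonian $H=H_\Lambda+\sum_j\hat W_j$ satisfies
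\begin{equation}\label{eq:ring}
\Big|\log\Tr e^{-\beta H}-\sum_{j=1}^m\Phi(\beta,W_j)\Big|\le C_I\ .
\end{equation}
In particular $\Phi(\beta,W)$ is convex in $\beta$, and $\Phi(\beta,W)/\beta$ is nonincreasing.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:ring} in Appendix \ref{app:ring}, $\log(\Tr e^{-\beta H}/Z_0)$ differs from $\log z(\beta,\sum_j\hat W_j)$ by at most $1$ if $R$ is large, depending only on $I$ and $k$. Now \eqref{eq:ring} follows from Proposition \ref{prop:factor} and \eqref{eq:Z0}.

If all $W_j$ equal $W$, we obtain $\Phi(\beta,W)=\lim_mm^{-1}\log\Tr e^{-\beta H}$ on $I$. The function $\log\Tr e^{-\beta H}$ is convex, and its quotient by $\beta$ is nonincreasing. Both properties pass to the limit.
\end{proof}

Thus the impurity entropy $(1-\beta\partial_\beta)\log z$, increased by $k\pi L/3\beta$, is nonnegative and grows with the temperature. This holds at any strength of the interaction. For a noninteracting scatterer it is a thermal average of Wigner's lower bound on the time delay \cite{wigner}.

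\subsection{The case of a conduction band}\label{sec:band}
We split the band into a chiral part and a part with a gap. Choose $\theta\in C_c^\infty(\RR)$ with $0\le\theta\le1$, equal to $1$ on some interval $[-\delta,\delta]$, and supported where $\rho$ is smooth and positive. Let $f_0$ be the Schwartz function with unitary Fourier transform $\theta\sqrt\rho$. The measure $\nu'=(1-\theta^2)\nu$ is supported in $\delta\le|\e|\le D$ for some $D$.

In $L^2(\RR,dx)\oplus L^2(\nu')$, with Hamiltonian $p\oplus\e$, the vector $(f_0,1)$ has spectral measure $\nu$. We identify its cyclic subspace with $L^2(\nu)$, and from now on build $\A$ over the larger space. By \eqref{eq:z} this changes neither the partition functions nor the states on the original algebra.

Call $B\in\A$ \emph{admissible} if it is a self-adjoint even polynomial in the $S^a$ and in fields whose test functions are either compactly supported in $L^2(\RR,dx)$, or of the form $\e^j1_{\pm\e>0}$ in $L^2(\nu')$. Admissible elements are dense in the self-adjoint part of $\A$. We fix one of them and consider
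\begin{equation}\label{eq:W}
W=V-hB\ ,\qquad|J|\le1,\quad|h|\le1\ .
\end{equation}
In this subsection the constants $C,c,\beta_*$ depend only on $\nu$, $k$ and $B$.

\begin{proposition}\label{prop:approx}
For $\beta\ge\beta_*$ there are slab interactions $V^\beta$, $B^\beta$ of width $\beta^{1/2}$, with $\|B^\beta\|=\|B\|$, such that
\[\big|\Phi(b,V^\beta-hB^\beta)-\log z(b,V-hB)\big|\le C\beta^{-1/2}\qquad\text{for }\beta\le b\le\beta^2\ .\]
\end{proposition}
\begin{proof}
Put $L=\beta^{1/2}$ and restrict $f_0$ to $[-L/2,L/2]$. This changes $V$ by $O(\beta^{-3})$ in norm, and hence $\log z(b,W)$ by $O(\beta^{-1})$. For large $\beta$ the chiral test functions of $B$ are supported in the same interval. We translate the interval to $[0,L]$.

Next we replace $L^2(\nu')$ by the span of the functions $\e^j1_{\pm\e>0}$ with $j\le N=\lceil\beta^3\rceil$, and $\e$ by its compression $\e_N$ to this subspace. The spectrum of $\e_N$ lies in $\delta\le|\e|\le D$. For large $\beta$ the subspace contains the test functions occurring in $W$, so norms are unchanged. On these test functions $P(\e)$ and $P(\e_N)$ agree whenever $P$ is, on each half axis, a polynomial of degree at most $N/2$.

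The function $e^{-\tau\e}(1+e^{-b\e})^{-1}$ is analytic and bounded in $|\mathrm{Re}\,\e|>\delta/2$, uniformly in $b\ge1$ and $0\le\tau\le b$. By Bernstein's theorem it is approximated on $\delta\le|\e|\le D$ by such a $P$ up to $Ce^{-cN}$. So every contraction changes by at most $Ce^{-cN}$.

Let $r$ be the degree of $W$ in the fields. By Wick's theorem the $n$-th term of \eqref{eq:z} changes by at most $(C\beta^2)^n(rn+1)!\,e^{-cN}$. We use this for $n\le\beta^{5/2}$. The terms with larger $n$ are bounded in both series by $2(C\beta^2)^n/n!$, by (A1). For large $\beta$ the total change of $z$ is therefore at most $e^{-\beta^{5/2}}$. Since $z\ge e^{-C\beta^2}$ by (A2), the change of $\log z$ is $O(\beta^{-1})$.

Finally we count the finitely many modes of $\e_N$, including spin and channel, as the space $\mathfrak m$ of the impurity. Their free Hamiltonian, with ground state energy $0$, is added to the truncated $V$; this defines $V^\beta$. The element $B^\beta$ is the translate of $B$. By (A2) this step multiplies $z$ by the free partition function of these modes, whose logarithm is at most $CNe^{-\beta\delta}$. The remaining term $k\pi L/6b$ in $\Phi$ is $O(\beta^{-1/2})$.
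\end{proof}

Proposition \ref{prop:approx} gives no control of derivatives. We therefore measure the entropy by a finite difference, in which terms linear in $\beta$ cancel:
\[s(\beta,W)=2\log z(\beta,W)-\log z(2\beta,W)\ .\]

\begin{theorem}\label{thm:g}
For $W$ as in \eqref{eq:W} the limits
\[E(W)=-\lim_{\beta\to\infty}\beta^{-1}\log z(\beta,W)\ ,\qquad\log g(W)=\lim_{\beta\to\infty}\Psi(\beta,W)\]
exist, where $\Psi(\beta,W)=\log z(\beta,W)+\beta E(W)$. For $\beta\ge\beta_*$ one has $|\Psi(\beta,W)|\le C$ and
\begin{equation}\label{eq:gbound}
0\le\log g(W)\le s(\beta,W)+C\beta^{-1/2}\ .
\end{equation}
\end{theorem}
\begin{proof}
We omit $W$ from the notation and take $\beta_*\ge4$. By Theorem \ref{thm:ring} and Proposition \ref{prop:approx}, $\log z$ differs on $[\beta,\beta^2]$ by $O(\beta^{-1/2})$ from a convex function $\Phi(b)$ for which $\Phi(b)/b$ is nonincreasing.

The second property gives
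\[\frac{\log z(\beta')}{\beta'}\le\frac{\log z(\beta)}\beta+C\beta^{-3/2}\qquad(\beta\le\beta'\le2\beta)\ .\]
The errors are summable over dyadic scales, so the inequality holds for all $\beta'\ge\beta$ with a larger constant. Since $\beta^{-1}\log z$ is bounded, $E$ exists. The case $\beta'=2\beta$ also shows that $s(\beta)\ge-C\beta^{-1/2}$.

Convexity at the points $\beta,2\beta,4\beta$ gives $s(2\beta)\le s(\beta)+C\beta^{-1/2}$. Summing, we get $s(2^j\beta)\le s(\beta)+C\beta^{-1/2}$ for all $j\ge0$. By (A2), $s$ is bounded on $[\beta_*,2\beta_*]$, and hence on $[\beta_*,\infty)$. The telescoping sum
\[\Psi(\beta)=\sum_{j\ge0}2^{-j-1}s(2^j\beta)\]
now shows that $\Psi$ is bounded and that
\[-C\beta^{-1/2}\le\Psi(\beta)\le s(\beta)+C\beta^{-1/2}\ .\]

Lastly we use convexity at $\beta,\beta',\beta^2$ with $\beta\le\beta'\le2\beta$. The bounded value $\Psi(\beta^2)$ enters with a weight $O(1/\beta)$, so $\Psi(\beta')\le\Psi(\beta)+C\beta^{-1/2}$. As before this extends to all $\beta'\ge\beta$. Thus $\Psi$ converges, and its limit satisfies \eqref{eq:gbound}.
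\end{proof}

The number $\log g$ is the residual entropy in the sense of \cite{al}.

\subsection{Degeneracy and residual entropy}\label{sec:deg}
In general $g$ is not an integer, so it does not count states. The stack shows that it still bounds their number.

\begin{theorem}\label{thm:criterion}
Let $|J|\le1$ and $g(V)<2$. Then $V$ has exactly one zero temperature state. It is a pure ground state of $\alpha^V$, and the kernel of the Hamiltonian in its GNS representation is one-dimensional.
\end{theorem}
\begin{proof}
We first treat a single zero temperature state $\omega=\lim\omega_{\beta_n}^{V+W_n}$; such states exist by compactness. From \eqref{eq:jensen} with $W'=0$ we get $\omega_\beta^W(A^*[H_W,A])\ge-\|A\|^2/\beta$. Hence $\omega(A^*[H_V,A])\ge0$, and $\omega$ is a ground state. In its GNS representation $(\pi,\Omega)$ the dynamics is implemented by a Hamiltonian $H_\omega\ge0$ with $H_\omega\Omega=0$ and $e^{itH_\omega}\in\pi(\A)''$ \cite[Proposition 5.3.19]{br}.

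Now take $W=V+W_n$ and $W'=-hB$ in \eqref{eq:jensen}, with $B$ admissible and $\omega(A^*A)=1$. We divide by $\beta_n$ and use (A2) and Theorem \ref{thm:g}. In the limit,
\[E(V-hB)\le E(V)+\big\langle\pi(A)\Omega,(H_\omega-h\pi(B))\,\pi(A)\Omega\big\rangle\ .\]
The vectors $\pi(A)\Omega$ with $A$ in the domain of the generator form a core of $H_\omega$. Therefore
\begin{equation}\label{eq:sub}
E(V-hB)\le E(V)-h\langle\xi,\pi(B)\xi\rangle\qquad\text{for all unit vectors }\xi\in\ker H_\omega\ .
\end{equation}

Let $\omega_1,\omega_2$ be zero temperature states and put $\omega=\frac12(\omega_1+\omega_2)$. This is again a ground state. Its GNS representation, together with its Hamiltonian, is contained in the direct sum of those of $\omega_1$ and $\omega_2$. So \eqref{eq:sub} holds for $\omega$ as well. Let $P_0\in\pi(\A)''$ be the projection onto $\ker H_\omega$. We claim that
\begin{equation}\label{eq:claim}
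P_0\,\pi(\A)''P_0=\CC P_0\ .
\end{equation}
This proves the theorem. Indeed, it implies $P_0\pi(A)\Omega=\omega(A)\Omega$, so $P_0$ projects onto $\CC\Omega$. Every element of $\pi(\A)'$ commutes with $P_0$ and is therefore a multiple of $1$. Thus $\omega$ is pure and $\omega_1=\omega_2$.

Suppose that \eqref{eq:claim} fails. Then there is a projection $P\in\pi(\A)''$ with $0\ne P\le P_0$ and $P\ne P_0$. Choose unit vectors $\xi_+$ and $\xi_-$ in the ranges of $P$ and $P_0-P$, and let $0<\eta<\frac12$. Kaplansky's density theorem, applied to $2P-1$, gives an admissible $B$ with $\|B\|\le1$ and $\pm\langle\xi_\pm,\pi(B)\xi_\pm\rangle\ge1-\eta$. Writing $E=E(V)$, we conclude from \eqref{eq:sub} that
\begin{equation}\label{eq:cusp}
E(V-hB)\le E-(1-\eta)|h|\ ,\qquad|h|\le1\ .
\end{equation}

We use this cusp to write one bit into each slab. Fix a large $\beta$ and apply Theorem \ref{thm:ring} with $I=[\beta,\beta^2]$. Let $H$ be the ring Hamiltonian for a stack of $m$ copies of $V^\beta$, and let $B_j$ be the copy of $B^\beta$ in the $j$-th slab. The $B_j$ are commuting self-adjoint contractions. For $\sigma\in\{\pm1\}^m$ put
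\[H^\sigma=H-\beta^{-1}\sum_j\sigma_jB_j\ .\]
By \eqref{eq:ring}, Proposition \ref{prop:approx} and the bound on $\Psi$,
\[\Big|\log\Tr e^{-bH^\sigma}+b\sum_jE(V-\sigma_jB/\beta)\Big|\le Cm\qquad(b\in I,\ m\ge C_I)\ .\]
Here and below $C$ is independent of $\beta$, $m$ and $\sigma$. The same estimate holds for $H$, with $\sigma_j=0$.

The lowest eigenvalue $e_0$ of a Hamiltonian with partition function $Z(b)$ satisfies
\[e^{-be_0}\le Z(b)\le e^{-be_0/2}Z(b/2)\ .\]
We take $b=\beta^2$ and use \eqref{eq:cusp}. If $\langle\,\cdot\,\rangle_\sigma$ denotes the expectation value in a ground state vector of $H^\sigma$, we obtain
\[\beta H\ge m\Big(\beta E-\frac C\beta\Big)\ ,\qquad
\beta\langle H\rangle_\sigma-\sum_j\sigma_j\langle B_j\rangle_\sigma\le m\Big(\beta E-1+\eta+\frac C\beta\Big)\ .\]
Since $\|B_j\|\le1$, it follows for $\beta\ge2C/\eta$ that
\begin{equation}\label{eq:bits}
\frac1m\sum_j\sigma_j\langle B_j\rangle_\sigma\ge1-2\eta\ ,\qquad\beta\langle H\rangle_\sigma\le m(\beta E+2\eta)\ .
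\end{equation}

Let $\varrho$ be the uniform mixture of these $2^m$ pure states. Measure the commuting effects $\frac12(1\pm B_j)$ jointly, and call the outcomes $y_j=\pm1$. By \eqref{eq:bits} the probability of $y_j\ne\sigma_j$, averaged over $j$, is at most $\eta$. Let $\mathsf h$ be the binary entropy function. By subadditivity and concavity, the conditional entropy of $\sigma$ given $y$ is at most $m\,\mathsf h(\eta)$. Holevo's theorem \cite{holevo} bounds the mutual information of $\sigma$ and $y$ by the von Neumann entropy $S(\varrho)$. Hence $S(\varrho)\ge m(\log2-\mathsf h(\eta))$, and the Gibbs variational principle gives
\[\log\Tr e^{-\beta H}\ge S(\varrho)-\beta\Tr\varrho H\ge m\big(\log2-\mathsf h(\eta)-2\eta-\beta E\big)\ .\]
We divide by $m$ and let $m\to\infty$. By \eqref{eq:ring} and Proposition \ref{prop:approx},
\[\Psi(\beta,V)\ge\log2-\mathsf h(\eta)-2\eta-C\beta^{-1/2}\ .\]
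Letting $\beta\to\infty$ and then $\eta\to0$ we find $g(V)\ge2$, contrary to the hypothesis.
\end{proof}

\section{Entropy and screening of the Kondo impurity}
So far the sign of $J$ has played no role. We now verify the hypothesis of Theorem \ref{thm:criterion} for small $J>0$. From here on the constants depend only on $\nu$ and $k$.

\subsection{Weak coupling}
The third order term below is a classical result of formal perturbation theory \cite{hewson}. We need it with a remainder estimate which is valid when $\beta$ is a large power of $1/J$.

\begin{proposition}\label{prop:entropy}
There is $c>0$ such that for $\beta\ge4$ and $|J|\log\beta\le c$
\[s(\beta,V)=\log2-\frac{k\pi^2}4(\rho_0J)^3+O\big(J^2\beta^{-1}\log^2\beta+J^4\log^4\beta\big)\ .\]
\end{proposition}
\begin{proof}
Let $C_\beta(\tau)=\int G(\tau)\,d\nu$ be the propagator at the impurity. A \emph{loop} $\gamma$ is a cyclic sequence $(\tau_1,\dots,\tau_r)$ of points on the circle $\RR/\beta\ZZ$. We give it the measure $d\gamma=d^r\tau/r$, summed over $r$, and the amplitude
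\[A(\gamma)=-k(-J)^r\,C_\beta(\tau_1-\tau_2)\cdots C_\beta(\tau_r-\tau_1)\ .\]
Wick's theorem gives the identity of power series in $J$
\begin{equation}\label{eq:loops}
\tfrac12z(\beta,V)=\sum_{M\ge0}\frac1{M!}\int d\gamma_1\cdots d\gamma_M\,A(\gamma_1)\cdots A(\gamma_M)\,w(\gamma_1,\dots,\gamma_M)\ .
\end{equation}
The spin factor $w$ is formed as follows. Each point receives an index $a\in\{1,2,3\}$, and each loop contributes $\Tr T^{a_1}\cdots T^{a_r}$. These factors are multiplied by $\frac12\Tr$ of the time ordered product of all $S^a$, and the indices are summed. Only loops with $r\ge2$ occur, because $\Tr T^a=0$.

Write $\log(z/2)=\sum_{n\ge2}a_n(\beta)J^n$. In second and third order there is a single loop. We use $\Tr T^aT^b=\frac12\delta_{ab}$ and $\Tr T^aT^bT^c=\frac i4\epsilon_{abc}$, and add the two orientations of the triangle. This gives
\begin{equation}\label{eq:a23}
a_2=\frac{3k}8\,\beta I_2\ ,\qquad a_3=\frac k{16}\,\beta(I_3^++I_3^-)\ ,
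\end{equation}
where $c_+(u)=C_\beta(u)$, $c_-(u)=C_\beta(\beta-u)$ and
\[I_2=\int_0^{\beta/2}c_+(u)c_-(u)\,du\ ,\qquad
I_3^\pm=\int_{u,v>0,\ u+v<\beta}c_\pm(u)c_\pm(v)c_\pm(\beta-u-v)\,du\,dv\ .\]
By Proposition \ref{prop:low} in Appendix \ref{app:pert},
\[2a_2(\beta)-a_2(2\beta)=O\Big(\frac{\log\beta}\beta\Big)\ ,\qquad
2a_3(\beta)-a_3(2\beta)=-\frac{k\pi^2}4\rho_0^3+O\Big(\frac{\log^2\beta}\beta\Big)\ .\]
By Proposition \ref{prop:high} the series $\sum a_nJ^n$ converges at $\beta$ and at $2\beta$ if $c$ is small. It represents $\log(z/2)$ there, since $z$ is entire in $J$. The same proposition bounds the contribution of the orders $n\ge4$ to $s$ by $\sum_{n\ge4}(C|J|\log\beta)^n$.
\end{proof}

\subsection{Zero temperature}
The magnetization of the impurity in a local field $h$, and its susceptibility, are
\[\mathcal M(\beta,h)=\omega_\beta^{V-hS^3}(S^3)\ ,\qquad\chi(\beta)=\partial_h\mathcal M(\beta,0)\ .\]
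For $J=0$ they equal $\frac12\tanh(\beta h/2)$ and $\beta/4$.

\begin{theorem}\label{thm:main}
Let $\nu$ be as in section \ref{sec:model} and $k\ge1$. There is $J_0>0$ such that the following holds for $0<J<J_0$.
\begin{enumerate}
\item The residual entropy exists, and $0\le\log g(V)\le\log2-\frac{k\pi^2}8(\rho_0J)^3$.
\item As $\beta\to\infty$ and $\|W\|\to0$, in any manner, the states $\omega_\beta^{V+W}$ converge on $\A$ to one state $\omega_\infty$. It is a pure, $SU(2)$ invariant ground state, and it is nondegenerate in its GNS representation.
\item The moment is screened:
\[\lim_{\beta\to\infty,\ h\to0}\mathcal M(\beta,h)=0\ ,\qquad\lim_{\beta\to\infty}\chi(\beta)/\beta=0\ ,\qquad
\lim_{t\to\infty}\frac1t\int_0^t\omega_\infty\big(S^3\alpha^V_u(S^3)\big)du=0\ .\]
\end{enumerate}
\end{theorem}
\begin{proof}
We apply Theorem \ref{thm:g} with $B=0$, so that its constants depend only on $\nu$ and $k$. At $\beta=J^{-8}$, the estimate \eqref{eq:gbound} and Proposition \ref{prop:entropy} give
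\[0\le\log g(V)\le\log2-\frac{k\pi^2}4(\rho_0J)^3+O\big(J^4\log^4(1/J)\big)\ .\]
This proves the first statement for small $J$.

By Theorem \ref{thm:criterion} there is exactly one zero temperature state $\omega_\infty$, and the convergence follows by compactness. The state is $SU(2)$ invariant because the $\omega_\beta^V$ are. The GNS space of the original algebra of section \ref{sec:model} is an invariant subspace of that of the enlarged one. So the ground state is nondegenerate there too, and hence pure.

The first limit in the third statement is $\omega_\infty(S^3)=0$. The last one is $\omega_\infty(S^3)^2=0$, by the mean ergodic theorem and nondegeneracy. For the second consider
\[F_\beta(x)=z(\beta,V-xS^3/\beta)/z(\beta,V)\ .\]
By (A1) and (A2) this function is entire and bounded by $e^{|x|/2}$. For real $x$ we have $\log F_\beta(x)=\int_0^x\mathcal M(\beta,y/\beta)\,dy\to0$. Vitali's theorem gives $\chi(\beta)/\beta=F_\beta''(0)\to0$.
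\end{proof}

\section{Conclusion}
We have shown that a weak antiferromagnetic exchange removes the magnetic moment of a spin $\frac12$ impurity in a metal. The crossover takes place at exponentially small temperatures, where we compute nothing. The entropy is already below $\log2$ at the temperature $J^8$, and the thermodynamics of the stack prevents it from recovering. For $J<0$ the cubic term has the opposite sign, and the criterion does not apply, in agreement with the expected survival of the moment.

The width of the slab has the same function as in \cite{fl}. It is large enough for the interaction to be a well defined local operator. At the same time it is small compared with the thermal length, so that the free electrons inside it carry almost no entropy.

Several predictions remain unproved. For $k=1$ the susceptibility is expected to be bounded at zero temperature, which is stronger than the vanishing of the Curie constant. For $k\ge2$ it is expected to diverge, although more slowly than $\beta$. The predicted degeneracy is $g=2\cos(\pi/(k+2))$ \cite{al}, while we obtain $1\le g<2$. The argument gives no rate of convergence, and hence no lower bound on the Kondo temperature. We also make no claim for couplings above $J_0$.

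Theorem \ref{thm:ring} holds for arbitrary interactions of finite width, and \eqref{eq:gbound} needs the free energy at two temperatures only. This suggests that larger couplings, or the Anderson model, could be treated by combining the present inequalities with a controlled computation at positive temperature.

\appendix
\section{Comparison of ring and line}\label{app:ring}
The point of the following estimate is its uniformity in the number and the strength of the impurities.

\begin{proposition}\label{prop:ring}
Let $W$ be a stack in $[0,mL]$ and $\Lambda=mL+R$ with $R>2$. Let $\zeta$ run over the frequencies $(\pi/\beta)(2\ZZ+1)$. If
\[\eta:=2k\beta\sum_\zeta e^{-|\zeta|(R-2)}\le\tfrac1{10}\ ,\]
then $\big|\log\big(\Tr e^{-\beta(H_\Lambda+W)}/Z_0\big)-\log z(\beta,W)\big|\le1$.
\end{proposition}
\begin{proof}
Both quantities are given by the series \eqref{eq:z}, with the two-point function of the ring or of the line. We show that the former arises from the latter by a weak feedback from one end of the stack to the other.

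Write $G(\tau)=\beta^{-1}\sum_\zeta e^{-i\zeta\tau}G_\zeta$ with $G_\zeta=(p-i\zeta)^{-1}$. Since $G_{-\zeta}=G_\zeta^*$, it suffices to consider $\zeta>0$. On the line $G_\zeta$ has the kernel $i\,1_{x>y}\,e^{-\zeta(x-y)}$. On the ring, for $x,y\in[0,mL]$, the antiperiodic images add the term
\begin{equation}\label{eq:images}
-i\,e^{-\zeta(x-y)}\,(1+e^{\zeta\Lambda})^{-1}\ .
\end{equation}

Let $u$ and $v$ be the indicator functions of $[-1,0]$ and $[mL,mL+1]$ on the line. Put
\[Q_\zeta=q_\zeta\,|u\rangle\langle v|\ ,\qquad q_\zeta=\frac{e^{-\zeta\Lambda}}{\langle v,G_\zeta u\rangle}\ ,\qquad Q_{-\zeta}=Q_\zeta^*\ .\]
Since $|\langle v,G_\zeta u\rangle|\ge e^{-\zeta(mL+2)}$, we have $|q_\zeta|\le e^{-\zeta(R-2)}$. The formula for a perturbation of rank one gives
\[(p-i\zeta+Q_\zeta)^{-1}-G_\zeta=-\frac1{1+e^{\zeta\Lambda}}\,\frac{G_\zeta|u\rangle\langle v|G_\zeta}{\langle v,G_\zeta u\rangle}\ .\]
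For $x,y\in[0,mL]$ the kernel of the right hand side is exactly \eqref{eq:images}.

Let $\mathcal Q=\int_0^\beta\!\int_0^\beta a^*(\tau)Q(\tau-\tau')a(\tau')\,d\tau\,d\tau'$, summed over spin and channel, where $Q(\tau)=\beta^{-1}\sum_\zeta e^{-i\zeta\tau}Q_\zeta$. It is an integral of products of two fields of norm $1$, and its coefficients have total variation at most $\eta$. Insert $e^{-\mathcal Q}$ under $\T$ and normalize. By Wick's theorem this replaces the two-point function $G$ by $G-GQG+GQGQG-\cdots$. On $[0,mL]$ this is the two-point function of the ring. All series converge absolutely by (A1). Hence
\[\frac{\Tr e^{-\beta(H_\Lambda+W)}}{Z_0}=\frac{\big\langle\T e^{-\int W-\mathcal Q}\big\rangle_\beta}{\omega_\beta^0(\T e^{-\mathcal Q})}=z(\beta,W)\,\frac{\omega_\beta^W(\T e^{-\mathcal Q})}{\omega_\beta^0(\T e^{-\mathcal Q})}\ .\]
In the last numerator the time dependence is that of $\alpha^W$. By (A1), applied to the two KMS states, the numerator and the denominator each differ from $1$ by at most $e^\eta-1$. The assertion follows.
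\end{proof}

\section{Propositions for the perturbative expansion}\label{app:pert}
We begin with the propagator. Put
\[c_\pm^\infty(u)=\int_{\pm\e>0}e^{-u|\e|}d\nu\ ,\qquad\kappa(u)=\frac\pi{\beta\sin(\pi u/\beta)}\ .\]
The assumption on $\nu$ implies
\begin{equation}\label{eq:cinf}
c_\pm^\infty(u)=O\Big(\frac1{1+u}\Big)\ ,\qquad c_\pm^\infty(u)=\frac{\rho_0}u+O\Big(\frac1{u(1+u)}\Big)\ .
\end{equation}
For $0<u\le2\beta/3$ the integrand of $c_\pm-c_\pm^\infty$ is bounded by $e^{-\beta|\e|/3}$. Replacing $d\nu$ by $\rho_0\,d\e$ in this difference therefore costs $O(\beta^{-2})$. Since $\int_\RR G(u)\,d\e=\kappa(u)$, we obtain in this range
\begin{equation}\label{eq:cbeta}
c_\pm(u)=c_\pm^\infty(u)+\rho_0\Big(\kappa(u)-\frac1u\Big)+O(\beta^{-2})\ ,\qquad\kappa(u)-\frac1u=O\Big(\frac u{\beta^2}\Big)\ .
\end{equation}

\begin{proposition}\label{prop:low}
There are constants $e_2$, $e_3^\pm$ such that for $\beta\ge4$
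\[I_2=e_2+O\Big(\frac{\log\beta}{\beta^2}\Big)\ ,\qquad I_3^\pm=e_3^\pm-\frac{2\pi^2\rho_0^3}\beta+O\Big(\frac{\log^2\beta}{\beta^2}\Big)\ .\]
\end{proposition}
\begin{proof}
We use the following observation twice. For $i=1,2$ and $0<v\le\beta$ let $F_i=F_i^\infty+\Delta_i+O(\vartheta)$, where $\beta^{-2}\le\vartheta\le\beta^{-1}$. Suppose that
\[F_i^\infty=O\Big(\frac1{1+v}\Big)\ ,\qquad F_i^\infty=F_i^0+O\Big(\frac1{v(1+v)}\Big)\ ,\qquad\Delta_i=O\Big(\frac v{\beta^2}\Big)\ .\]
Multiplying out, we find
\begin{equation}\label{eq:product}
F_1F_2-F_1^\infty F_2^\infty=(F_1^0+\Delta_1)(F_2^0+\Delta_2)-F_1^0F_2^0+O\Big(\frac\vartheta{1+v}\Big)\ .
\end{equation}
In both applications the bounds on $F_i^\infty$ hold for all $v$, so $F_1^\infty F_2^\infty-F_1^0F_2^0=O(v^{-3})$ at infinity. Integrals of this difference over $v\ge\beta/3$ are $O(\beta^{-2})$.

Reflection of $\nu$ exchanges $I_3^+$ and $I_3^-$, so we only treat $I_3^+$. Ordering its three arguments by size gives
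\[I_3^+=6\int_0^{\beta/3}c_+(u)P(u)\,du\ ,\qquad P(u)=\int_u^{(\beta-u)/2}c_+(v)c_-(u+v)\,dv\ .\]
Moreover $I_2=P(0)$. Let $P^\infty(u)=\int_u^\infty c_+^\infty(v)c_-^\infty(u+v)\,dv$. It satisfies \eqref{eq:cinf} with $\rho_0$ replaced by $\rho_0^2\log2$. We have the elementary integrals
\[\int_u^{(\beta-u)/2}\kappa(v)\kappa(u+v)\,dv=\kappa(u)\log\Big(2\cos\frac{\pi u}\beta\Big)\ ,\qquad\int_u^\infty\frac{dv}{v(u+v)}=\frac{\log2}u\ .\]
For $v\ge u$ we apply \eqref{eq:product} to $c_+(v)$ and $c_-(u+v)$, with $\vartheta=\beta^{-2}$. Integration over $v$ gives
\[P(u)=P^\infty(u)+\rho_0^2\Big[\kappa(u)\log\Big(2\cos\frac{\pi u}\beta\Big)-\frac{\log2}u\Big]+O\Big(\frac{\log\beta}{\beta^2}\Big)\ ,\]
uniformly in $0<u\le\beta/3$. The bracket is $O(u/\beta^2)$. The limit $u\to0$ proves the claim for $I_2$.

Now we apply \eqref{eq:product} to $c_+$ and $P$, with $\vartheta=\beta^{-2}\log\beta$. With $e_3^+=6\int_0^\infty c_+^\infty P^\infty du$ we get
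\[I_3^+=e_3^++6\rho_0^3\lim_{a\to0}\Big[\int_a^{\beta/3}\kappa(u)^2\log\Big(2\cos\frac{\pi u}\beta\Big)du-\frac{\log2}a\Big]+O\Big(\frac{\log^2\beta}{\beta^2}\Big)\ .\]
The integrand has the primitive
\[-\frac\pi\beta\cot\frac{\pi u}\beta\,\log\Big(2\cos\frac{\pi u}\beta\Big)-\frac{\pi^2u}{\beta^2}\ .\]
The logarithm vanishes at $u=\beta/3$, so the limit equals $-\pi^2/3\beta$.
\end{proof}

In higher orders one has to take into account that the correlations of the free spin do not decay in time. Rotation invariance serves as a substitute.

\begin{proposition}\label{prop:high}
For $\beta\ge4$ and all $n$,
\[|a_n(\beta)|\le\beta(C\log\beta)^n\ ,\qquad|2a_n(\beta)-a_n(2\beta)|\le(C\log\beta)^n\ .\]
\end{proposition}
\begin{proof}
Let $\Gamma=(\gamma_1,\dots,\gamma_M)$ be a family of loops with $n$ points in total, all distinct. The spin factor $w(\Gamma)$ depends on the times only through their cyclic order, and $|w(\Gamma)|\le(3/4)^n2^M\le2^n$.

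We say that two disjoint finite subsets of the circle \emph{cross} if one of them is not contained in a single gap of the other. This relation is symmetric and makes $\Gamma$ into a graph. If a set crosses no loop of a connected family, the whole family lies in one of its gaps, because loops in different gaps do not cross. Applying this twice, we see that the point sets of different connected components of $\Gamma$ do not cross. Some component therefore occupies an arc which contains no other points.

The ordered product of the spin operators of this component, contracted with its loop traces, is $SU(2)$ invariant. It is thus a multiple of the identity, and the multiple is the spin factor of the component. By induction $w(\Gamma)$ is the product of the spin factors of the components. We can write this as
\[w(\Gamma)=\sum_{\{\Gamma_1,\dots,\Gamma_l\}}\ \prod_iw(\Gamma_i)\prod_{i<j}(1+f_{ij})\ .\]
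The sum runs over the partitions of $\Gamma$ into connected subfamilies. Here $f_{ij}=-1$ if a loop of $\Gamma_i$ crosses a loop of $\Gamma_j$, and $f_{ij}=0$ otherwise.

By the exponential formula, $\log(z/2)$ is given by \eqref{eq:loops} with $M\ge1$ and $w$ replaced by its connected part $w^c$. The latter is obtained by replacing $\prod(1+f_{ij})$ with the sum of $\prod f_{ij}$ over the connected graphs on $\{1,\dots,l\}$. By Penrose's inequality \cite{penrose}, the modulus of this sum is at most the number of spanning trees of the graph $\{f_{ij}=-1\}$. A partition together with such a tree can be encoded by a spanning tree of $\Gamma$ with a marked set of edges. Hence
\begin{equation}\label{eq:wc}
|w^c(\Gamma)|\le4^n\,\mathfrak t(\Gamma)\ ,
\end{equation}
where $\mathfrak t(\Gamma)$ is the number of spanning trees of $\Gamma$.

To each line $e$ of a loop we assign the shorter arc between its endpoints, and we let $\langle e\rangle$ be $1$ plus the length of this arc. By \eqref{eq:cinf} and \eqref{eq:cbeta} the propagator of $e$ is $O(\langle e\rangle^{-1})$. Put $\ell(\Gamma)=\sum_e\langle e\rangle$. We claim that
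\begin{equation}\label{eq:tree}
\sum_M\frac1{M!}\int_{n\text{ points}}d\gamma_1\cdots d\gamma_M\ \mathfrak t(\Gamma)\,\ell(\Gamma)\prod_e\langle e\rangle^{-1}\le\beta(C\log\beta)^n\ .
\end{equation}
Let $\lambda=2\log(1+\beta/2)$, the integral of $\langle e\rangle^{-1}$ over one endpoint. We split $\ell(\Gamma)$ into the contributions of the single loops. In each term we take the corresponding loop as the root of the tree, and integrate from the leaves.

If a loop with $r$ points crosses its parent, then some point of the parent lies on the arc of one of its $r$ lines $e$. Integration over the rigid rotations of the loop then gives a factor at most $\langle e\rangle$, which cancels the weight of $e$. The remaining lines give $\lambda^{r-1}$. The $r$ choices of $e$ cancel the factor $1/r$ in $d\gamma$. So the loop contributes at most $\lambda^{r-1}$ times the number of points of its parent. For the root, the factor from $\ell$ cancels one line in the same way, and we get $\beta\lambda^{r-1}$.

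By Cayley's formula, the product of the sizes of the parents, summed over the rooted trees, is $n^{M-1}$. There are at most $2^n$ choices for the sizes of the loops, and $\sum_Mn^{M-1}/M!\le e^n$. This proves \eqref{eq:tree}. Together with \eqref{eq:wc} and $\ell\ge1$ it gives the first assertion.

For the second we split the integrals on both circles, of lengths $\beta$ and $2\beta$, at $\ell(\Gamma)=\beta/2$. By \eqref{eq:tree} the parts with $\ell\ge\beta/2$ are bounded by $(C\log\beta)^n$.

If $\Gamma$ is connected and $\ell(\Gamma)<\beta/2$, the union of its arcs is a single arc of length less than $\beta/2$. Modulo rotations, these configurations are the same on both circles and have the same $w^c$. The rotations give the factors $\beta$ and $2\beta$. So in $2a_n(\beta)-a_n(2\beta)$ only the difference of the products of propagators remains. By \eqref{eq:cbeta}, on each line
\[|C_\beta-C_{2\beta}|\le\frac C\beta=\frac C{\langle e\rangle}\cdot\frac{\langle e\rangle}\beta\ .\]
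The difference of the products is therefore at most $C^n\beta^{-1}\ell(\Gamma)\prod_e\langle e\rangle^{-1}$. Another application of \eqref{eq:tree} completes the proof.
\end{proof}

\end{document}
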